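\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\qq}{\mathbb{Q}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\sJ}{\mathscr{J}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
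\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}

\title{The Chow ring of the universal Picard stack of plane curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the rational Chow ring of the universal Picard stack over the moduli stack of smooth plane curves of degree $d$, for every $d \geq 4$ and for line bundles of every degree. The ring is generated by tautological classes, and the relations among them are exactly those satisfied by Haiman's polarization operators acting on the Vandermonde determinant in $d-1$ variables. In particular, the dimension of the Chow ring of the universal Jacobian is a Catalan number, and its Beauville bigrading is given by the $q,t$-Catalan polynomial. More generally, we identify the Chow ring of the relative Jacobian of smooth degree $k$ spectral curves in $\cO_{\pp^1}(m)$ with the cohomology ring of the compactified Jacobian of $y^k = x^{mk-1}$.
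\end{abstract}

\maketitle

\section{Introduction}

The classical cycles on a Jacobian, such as the theta divisor and the Ceresa cycle, are defined uniformly as the curve varies. Their natural home is the Chow ring of the universal Picard stack over $\sM_g$. If $f$ denotes the universal curve over this stack and $\cL$ the universal line bundle, the \emph{tautological classes} are the polynomials in
\[\kappa_{i,j} = f_*\big(c_1(\omega_f)^{i+1} c_1(\cL)^j\big), \qquad i \geq -1,\ j \geq 0.\]
Over any natural locus in $\sM_g$, one would like to know whether these classes generate the Chow ring, and what their relations are. Throughout, we work over $\cc$ and use rational coefficients.

For the hyperelliptic locus, both questions were answered by Larson \cite{La}: after rigidification, the ring is $\qq[\theta]/(\theta^{g+1})$. Ghosh and Saha \cite{GS} recently gave another proof and treated bundles of rank $2$. In these cases the Chow ring embeds in the cohomology of a single fiber. This cannot happen once the Ceresa cycle is non-trivial, and we know of no computation for a sequence of non-hyperelliptic loci of unbounded genus.

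For smooth plane curves of degree $d$, there is partial information from two directions. The relative Jacobian is compactified by a moduli space of sheaves on $\pp^2$. The Chow ring of that space has tautological generators \cite{Be1,PS}, and its relations were found for $d \leq 5$ in \cite{KLMP}. On an individual Jacobian, the $g^2_d$ gives relations due to Herbaut and to van der Geer and Kouvidakis \cite{He,vdGK}, while Ikeda and Voisin \cite{Ik,Vo} proved non-vanishing results for the components of the class of a very general plane curve. In this paper, we determine the whole Chow ring of the universal family for every $d$.

Let $d \geq 4$ and $g = \binom{d-1}{2}$, and let $U \subset |\cO_{\pp^2}(d)|$ be the open set of smooth curves. We write $\sJ^e_d$ for the stack of degree $e$ line bundles on the universal curve over $[U/\PGL_3]$, and $J^e_d$ for its $\Gm$-rigidification. Set
\begin{equation} \label{pdef}
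\xi = c_1(\cL) - \frac{f^*\kappa_{0,1}}{2g-2} \qquad \text{and} \qquad p_j = \frac{f_*(\xi^{j+1})}{j+1} \quad \text{for } j \geq 1.
\end{equation}
The $p_j$ are tautological, and they descend to classes in $A^j(J^e_d)$. On a fiber, modulo algebraic equivalence, they are multiples of Beauville's generators \cite{Be3}. For example, $p_1 = -\theta$, and $p_2$ is Fourier dual to a multiple of the first component of the Ceresa cycle.

\begin{thm} \label{main}
Let $d \geq 4$, let $e$ be any integer, and put $n = d-1$. Then $A^*(J^e_d)$ is generated by $p_1, \ldots, p_{d-2}$, and there is an injective ring homomorphism
\[A^*(J^e_d) \hookrightarrow \frac{\qq[x_1, \ldots, x_n, y_1, \ldots, y_n]}{\langle x_1^j + \cdots + x_n^j : j \geq 1 \rangle}, \qquad p_j \mapsto \sum_{i=1}^n y_i x_i^j.\]
The dimension of $A^*(J^e_d)$ is the Catalan number $\frac{1}{n+1}\binom{2n}{n}$. Finally, $A^*(\sJ^e_d)$ is the polynomial ring $A^*(J^e_d)[\kappa_{0,1}]$.
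\end{thm}

Equivalently, a polynomial in the $p_j$ vanishes if and only if the same polynomial in the operators $\sum_i y_i \partial_{x_i}^j$ annihilates $\prod_{a<b}(x_a - x_b)$. For quartics and quintics, this gives
\begin{align*}
A^*(J^e_4) &= \qq[p_1,p_2]/\langle p_1p_2,\ p_2^2,\ p_1^4 \rangle, \\
A^*(J^e_5) &= \qq[p_1,p_2,p_3]/\langle p_2^2 + 2p_1p_3,\ p_2p_3,\ p_3^2,\ p_1^3p_3,\ p_1^4p_2,\ p_1^7 \rangle.
\end{align*}

When $e = 0$, the Chow ring has a second grading \cite{DM}. We write $A^i_{(s)}$ for the subspace of $A^i$ on which pullback along multiplication by $N$ acts as $N^{2i-s}$.

\begin{cor} \label{qt}
Let $C_n(q,t)$ be the $q,t$-Catalan polynomial of Garsia and Haiman. Then
\[\sum_{i,s} \dim A^i_{(s)}(J^0_d)\, q^{g-i} t^{i-s} = C_{d-1}(q,t).\]
In particular, $\dim A^i(J^e_d)$ is the number of partitions of $i$ contained in $(d-2, d-3, \ldots, 1)$. There are no relations among $p_1, \ldots, p_{d-2}$ in codimension at most $d-2$, and the relations in codimension $d-1$ are spanned by $\sum_{j=1}^{d-2} p_jp_{d-1-j}$.
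\end{cor}

On a fiber, this first relation becomes one of those found in \cite{He,vdGK}. Only the $g+1$ powers of $\theta$ are visible in the cohomology of a fiber. In contrast, the cohomology of the total space sees the entire ring.

\begin{cor} \label{coh}
The cycle class map $A^*(J^e_d) \to H^*(J^e_d)$ is injective, and its image is the lowest weight part $\bigoplus_i W_iH^i(J^e_d)$.
\end{cor}

These results concern the total space. We make no claim about the kernel of restriction to the Chow ring of a very general fiber.

\subsection{Spectral curves}
A plane curve missing a fixed point lies in the total space of $\cO_{\pp^1}(1)$, and most of our argument works for any positive twist. Fix $k \geq 2$ and $m \geq 1$ with $mk \geq 3$. A \emph{spectral curve} is a curve
\begin{equation} \label{spec}
y^k + a_1y^{k-1} + \cdots + a_k = 0, \qquad a_i \in H^0(\pp^1, \cO(mi)),
\end{equation}
in the total space of $\cO_{\pp^1}(m)$. It has arithmetic genus $g = (k-1)(mk-2)/2$. Let $J^e_{k,m}$ be the relative Picard scheme of degree $e$ over the space of smooth spectral curves. Writing $z = c_1(\cO_{\pp^1}(1))$, we define $p_j \in A^j(J^e_{k,m})$ as in \eqref{pdef}, now using
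\[\xi = c_1(\cL) - \tfrac{1}{k} f^*f_*(c_1(\cL) z).\]
Let $\overline{J}_{k,mk-1}$ be the compactified Jacobian of the spectral curve $y^k = x^{mk-1}$.

\begin{thm} \label{spectral}
For every $e$, the ring $A^*(J^e_{k,m})$ is generated by $p_1, \ldots, p_{k-1}$, with relations independent of $e$, and there is an isomorphism of graded rings
\[A^*(J^e_{k,m}) \cong H^{2*}(\overline{J}_{k,mk-1}).\]
These rings have dimension $\frac{1}{mk+k-1}\binom{mk+k-1}{k}$.
\end{thm}

For $k = 2$, this is the ring $\qq[\theta]/(\theta^{g+1})$ of \cite{La}. In general, the ring on the right was studied by Oblomkov and Yun \cite{OY}, and an explicit presentation was recently given by Maulik, Shen and Yin \cite[Theorem 6.13]{MSY}. By Theorem \ref{spectral}, it is also a presentation of $A^*(J^e_{k,m})$. Our proofs do not use that presentation.

\subsection{Overview of the proof}
A sheaf on a spectral curve pushes forward to a vector bundle on $\pp^1$. Both $J^g_{k,m}$ and $\overline{J}_{k,mk-1}$ lie in a smooth moduli space $M$ of such sheaves, which carries a universal bundle $\E$ on $M \times \pp^1$. We show that both rings in Theorem \ref{spectral} are the quotient of $A^*(M)$ by the normalized Chern classes of $\E|_{M \times \infty}$.

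For hyperelliptic curves, pushing forward to $\pp^1$ is used in \cite{EW,La}, and the discriminant is excised in \cite{La} by means of a universal singular point and principal parts. We use these techniques as well. However, for $k \geq 3$, the dimension of the space of Higgs fields jumps with the splitting type, and we no longer have a vector bundle over a stack of bundles on $\pp^1$. Instead, in Section \ref{spaces}, we construct smooth spaces of chains of subsheaves and find generators for their Chow rings. This uses the diagonal argument of Ellingsrud--Str\o mme, Beauville and Markman \cite{ES,Be1,Ma}. In Section \ref{excise}, one of these spaces serves as the universal singular point. In Section \ref{cusp}, others allow us to pass to curves that are totally ramified at infinity, which contract to $y^k = x^{mk-1}$.

In Section \ref{plane}, we return to plane curves. We construct the homomorphism of Theorem \ref{main} from the sheaves on a curve with an ordinary point of multiplicity $d-1$. Haiman's theorems on diagonal harmonics \cite{Ha} give the dimension of its image, and Theorem \ref{spectral} then shows that it is injective.

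\begin{rem}
The connection between compactified Jacobians, affine Springer fibers and diagonal harmonics is well established; see \cite{GMa,CO,Kiv}. The polarization operators also appear in the homology of torus knots \cite{GMe}. Oblomkov and Yun \cite{OY} proved that $H^*(\overline{J}_{k,mk-1})$ is generated by tautological classes, using Markman's argument and a smooth space that contracts onto $\overline{J}_{k,mk-1}$. What is new here is the relation with cycles on the Jacobians of smooth curves.
\end{rem}

\section{Construction of the moduli spaces} \label{spaces}

\subsection{Sheaves on spectral curves}
Let $\gamma: T \to \pp^1$ be the total space of $\cO(m)$, and let $S \supset T$ be the Hirzebruch surface compactifying it. We write $\cO(j)$ for any pullback of $\cO_{\pp^1}(j)$. The surface $T$ is covered by two affine planes, with coordinates $(x,y)$ and $(v,u) = (1/x, y/x^m)$. We call the second one the \emph{chart at infinity}, and denote its origin by $o$. The bundle $\Omega_T$ is an extension of $\cO(-m)$ by $\cO(-2)$.

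Let $B$ be the vector space of equations \eqref{spec}, and let $B^\circ \subset B$ be the locus of smooth curves. Fix a polarization on $S$. Let $\overline{M}$ be the moduli space of stable pure one-dimensional sheaves $F$ on $S$ such that $\chi(F) = 1$ and $c_1(F)$ is the class of a spectral curve. Since $\chi(F) = 1$, the scheme $\overline{M}$ is projective and has a universal sheaf $\F$ \cite[Sections 4.3 and 4.6]{HL}. Stability means that every proper subsheaf has $\chi \leq 0$, so every non-zero quotient has $\chi \geq 1$.

Let $M \subset \overline{M}$ be the open set of sheaves supported in $T$. Taking Fitting supports gives a proper morphism $M \to B$, and the preimage of $B^\circ$ is $J^g_{k,m}$. For $F \in M$, the pushforward $E = \gamma_*F$ is a rank $k$ vector bundle on $\pp^1$. Multiplication by $y$ defines $\varphi: E \to E(m)$, and by \cite{BNR} there is a resolution on $T$
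\begin{equation} \label{res}
0 \rightarrow \gamma^*E(-m) \xrightarrow{\,y - \varphi\,} \gamma^*E \rightarrow F \rightarrow 0.
\end{equation}
For $j \geq 0$, we regard $F(-j)$ as a subsheaf of $F$ via multiplication by $v^j$.

\begin{lem} \label{van}
Let $F \in \overline{M}$ and $F' \in M$. If $F'(-2) \subset F'' \subset F'$, then $\Ext^2(F,F'') = 0$.
\end{lem}
\begin{proof}
Otherwise, Serre duality gives a non-zero map $F'' \to F \otimes \omega_S$. It is non-zero on $F'(-2)$, because $F''/F'(-2)$ has finite length and $F$ is pure. Let $I$ be the image of the resulting map $F' \to F \otimes \omega_S(2)$. As a non-zero quotient of $F'$, it has $\chi(I) \geq 1$. Since $I$ is supported in $T$, where $\omega_S = \cO(-m-2)$, the sheaf $I(m)$ embeds in $F$. But
\[\chi(I(m)) = \chi(I) + m \operatorname{rank} \gamma_*I \geq 2,\]
which contradicts the stability of $F$.
\end{proof}

In particular, $M$ is smooth of dimension $1 - \chi(F,F) = mk^2 + 1$.

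\subsection{Chern classes} \label{chern}
Let $\E = \gamma_*\F$ be the universal bundle on $M \times \pp^1$, and let $\E_\infty$ be its restriction to $M \times \infty$. The derived pushforward $R\pr_*\E$ on $M$ has rank $1$, so we may twist $\F$ to make its determinant trivial. Put $\epsilon = c_1(\E_\infty)/k$, and define $b_j, p_j \in A^j(M)$ by
\begin{equation} \label{bp}
\exp(-\epsilon) \ch(\E) = \sum_{j \geq 0} \frac{b_j + p_jz}{j!}.
\end{equation}
Thus $b_0 = k$, $b_1 = 0$ and $p_0 = 1-k$. We will check in Lemma \ref{bvan} that these $p_j$ extend the classes of the introduction. By Grothendieck--Riemann--Roch, $0 = c_1(R\pr_*\E) = \epsilon + p_1$. Hence, the K\"unneth components of $\ch(\E)$ are polynomials in the $b_j$ and $p_j$. We set
\[\fb = \langle b_j : j \geq 1 \rangle \subset A^*(M).\]

\subsection{Chains of subsheaves}
A \emph{type} $\tau$ consists of positive integers $r_1, \ldots, r_s$ and non-decreasing functions $\mu, \nu: \{0, \ldots, s\} \to \{0, \ldots, s\}$ such that
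\begin{equation} \label{type}
\mu(i) \geq i, \qquad \nu(i) \geq i, \qquad \text{and} \qquad \mu\nu(0) = \nu\mu(0) = \nu\nu(0) = s.
\end{equation}
Let $\overline{N}_\tau$ be the locally closed subscheme of the relative flag Quot scheme over $\overline{M}$ which parametrizes chains
\[F = F_0 \supset F_1 \supset \cdots \supset F_s\]
such that $F_{i-1}/F_i$ has length $r_i$ and is supported in the chart at infinity, and such that on this chart
\[uF_i \subset F_{\mu(i)} \qquad \text{and} \qquad vF_i \subset F_{\nu(i)}.\]
Let $N_\tau$ be the preimage of $M$. We allow $s = 0$, in which case $N_\tau = M$. The quotients $F_{i-1}/F_i$ form vector bundles $\Q_i$. We call $\tau$ \emph{punctual} if $\mu(i) > i$ for all $i < s$. In this case $F/F_s$ is supported at $o$, so $\overline{N}_\tau$ is projective.

We regard $Q = F/F_s$ as a vector space filtered by the subspaces $F_i/F_s$. Given two such spaces, let $\Hom_\mu(Q,Q')$ be the space of linear maps that send the $i$th step of the filtration into the $\mu(i)$th step for all $i$. Denote its dimension by $h_\mu$. We use the same notation for $\nu$ and for the identity function. The purpose of \eqref{type} is that composing a map in $\Hom_\mu$ with a map in $\Hom_\nu$, in either order, gives zero. In particular, the condition that $u$ and $v$ commute on $Q$ is automatic. Moreover $v^2Q = 0$, so Lemma \ref{van} applies to $F_s$. Therefore,
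\begin{equation} \label{surj}
\Ext^1(F,F') \to \Ext^1(F,Q') \ \text{ is surjective}
\end{equation}
for every $F \in \overline{M}$ and every chain $F'_\bullet \in N_\tau$. We also have $\Ext^2(F,Q') = 0$ because $F$ is pure, and $\chi(F,Q') = 0$ because $F$ has rank $0$.

\begin{lem} \label{smooth}
The scheme $N_\tau$ is smooth of pure dimension
\[\delta = \dim M + h_\mu + h_\nu - h_{\mathrm{id}}.\]
\end{lem}
\begin{proof}
Fix a filtered vector space $Q$ with graded pieces of dimensions $r_i$. Each point of the vector space $V = \Hom_\mu(Q,Q) \oplus \Hom_\nu(Q,Q)$ makes $Q$ a $\cc[u,v]$-module. Let $N'$ parametrize a point of $V$, a point $F \in M$, and a surjection of sheaves $\pi: F \to Q$. Then $N' \to N_\tau$ is a principal bundle for a parabolic group of dimension $h_{\mathrm{id}}$.

Consider the problem of lifting a point of $N'$ along a small extension of Artin rings. We can lift $Q$ and $F$, since $V$ and $M$ are smooth. The obstruction to lifting $\pi$ then lies in $\Ext^1(F,Q)$. Changing the lift of $F$ by a class in $\Ext^1(F,F)$ changes this obstruction, up to sign, by the image of that class under $\pi$. By \eqref{surj}, the obstruction can be made to vanish. Hence $N'$ is smooth. The same description shows that its tangent space has dimension $\dim V + \dim M + \chi(F,Q) = \dim V + \dim M$.
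\end{proof}

\subsection{Generators for the Chow ring of $N_\tau$}
The following proposition is the main result of this section.

\begin{prop} \label{gen}
If $\tau$ is punctual, then $A^*(N_\tau)$ is generated by the $b_j$, the $p_j$, and the Chern classes of the $\Q_i$. In particular, $N_\tau$ is irreducible if it is non-empty.
\end{prop}
\begin{proof}
Let $W \subset N_\tau$ be a closed subvariety, with closure $\overline{W} \subset \overline{N}_\tau$. We will realize the graph of $W$ as a degeneracy locus in $\overline{W} \times N_\tau$.

Given $F_\bullet \in \overline{W}$ and $F'_\bullet \in N_\tau$, consider the complex in degrees $0$ and $1$
\[P^\bullet = \big[\Hom_{\mathrm{id}}(Q,Q') \to \Hom_\mu(Q,Q') \oplus \Hom_\nu(Q,Q')\big], \qquad \psi \mapsto ([u,\psi],[v,\psi]).\]
The Koszul complex
\[\Hom_\cc(Q,Q') \to \Hom_\cc(Q,Q')^{\oplus 2} \to \Hom_\cc(Q,Q')\]
computes $\RHom_S(Q,Q')$. Its second differential is $(\psi_1,\psi_2) \mapsto [u,\psi_2] - [v,\psi_1]$, which vanishes on $P^1$ by \eqref{type}. Thus $P^\bullet$ is a subcomplex, and we obtain maps
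\[P^\bullet \to \RHom(Q,Q') \to \RHom(F,Q').\]
Subtracting this composition from the map induced by $F' \to Q'$, we define $K$ by the exact triangle
\[K \to \RHom(F,F') \oplus P^\bullet \to \RHom(F,Q').\]
Applied to the universal families, this construction gives a perfect complex $\K$ on $\overline{W} \times N_\tau$ whose derived fibers are the complexes $K$.

We have $\Ext^2(F,F') = \Ext^2(F,Q') = 0$. Together with \eqref{surj}, this shows that $K$ has cohomology only in degrees $0$ and $1$. Hence, $\K$ is represented by a map of vector bundles $\K^0 \to \K^1$. Its rank is
\[\operatorname{rank} \K^0 - \operatorname{rank} \K^1 = -mk^2 + h_{\mathrm{id}} - h_\mu - h_\nu = 1 - \delta.\]
The space $H^0(K)$ consists of the maps $F \to F'$ sending each $F_i$ into $F_i'$. By stability, such a map is zero or an isomorphism. In the second case it identifies the two chains, since the colengths agree. Therefore, $\K^0 \to \K^1$ fails to be injective exactly along the graph of $W$. By Lemma \ref{smooth}, this graph has codimension $\delta$, which is the expected codimension. The Porteous formula \cite[Theorem 14.4]{Fu} now says that $c_\delta(-\K) \cap [\overline{W} \times N_\tau]$ is a positive multiple of the class of the graph. Its pushforward to $N_\tau$ is a positive multiple of $[W]$.

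It remains to show that $\ch(\K)$ is a sum of external products whose second factors are polynomials in the stated classes. The terms of $P^\bullet$ are filtered by bundles $\Q_i^\vee \boxtimes \Q_j$, so they have this form. For the other terms, the projective bundle formula gives $K^0(S \times Z) = K^0(S) \otimes K^0(Z)$ for $Z = \overline{W}$ and $Z = N_\tau$. Moreover, $K^0(S)$ has a basis of line bundles, and its Euler form is unimodular. Hence, $\RHom(F,F')$ and $\RHom(F,Q')$ give sums of external products whose second factors are the pushforwards to $N_\tau$ of twists of the universal $F'$ and $Q'$ by line bundles on $S$. Every line bundle on $T$ is some $\cO(j)$, so these factors are $R\pr_*\E(j)$ and $\sum_i [\Q_i]$. Their Chern characters are polynomials in the stated classes.
\end{proof}

\subsection{Conventions}
From now on, the Chern roots of $\E$, and of the bundles derived from the universal sheaf by taking subquotients, are understood to be shifted by $-\epsilon$. For instance, $b_j$ is the $j$th power sum of the Chern roots of $\E_\infty$. Since $\epsilon = -p_1$, Proposition \ref{gen} remains true. The shift does not affect the Chern classes of the bundle of maps between two such bundles, or the formulas for pushforward from their Grassmann and flag bundles.

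We will also use the following consequence of \cite[Proposition 14.1]{Fu} without comment. Suppose an irreducible variety maps properly and bijectively onto the zero locus of a section of a vector bundle on a smooth variety, and that this locus has the expected codimension. Then the fundamental class pushes forward to a positive rational multiple of the top Chern class.

\section{Excising the singular curves} \label{excise}

Our aim in this section is to show that $A^*(J^g_{k,m}) = A^*(M)/\fb$. We first check that $\fb$ vanishes over the smooth curves. We then show that every class supported over the singular curves lies in $\fb$.

\subsection{Relations over smooth curves}
Let $f: \cC \to J^e_{k,m}$ be the universal curve. The class $k\xi$ is the first Chern class of $\cL^{\otimes k} \otimes f^*\langle \cL, \cO(1) \rangle^{-1}$, where the brackets denote the Deligne pairing. Scalar automorphisms of $\cL$ act trivially on this line bundle, so $\xi$ is defined on $\cC$ even if there is no Poincar\'e bundle.

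\begin{lem} \label{bvan}
For all $e$ and all $j \geq 1$, we have $f_*(\xi^jz) = 0$. When $e = g$, the classes $b_j$ and $p_j$ of \eqref{bp} restrict to $0$ and $f_*(\xi^{j+1})/(j+1)$.
\end{lem}
\begin{proof}
The diagonal of $T$ is cut out in $T \times_{\pp^1} T$ by a section of $\cO(m)$, so its class in $T \times T$ is $(z_1 + z_2) \cdot mz_1 = mz_1z_2$. Consider
\[\cC \xrightarrow{\ \Delta\ } \cC \times_{J^e_{k,m}} \cC \xrightarrow{\ \iota\ } \cC \times T.\]
The composition is the graph of $\cC \to T$, so $\iota_*[\Delta] = mz_1z_2$. The map $\iota$ is the inclusion of a divisor of class $mkz_2$. Applying $\iota^*$, we find $kz_2 [\Delta] = z_1z_2$. Multiplying by $\xi_1\xi_2^{j-1}$ and pushing forward gives
\[k f_*(\xi^jz) = f_*(\xi z) f_*(\xi^{j-1}z).\]
The right side is zero by the definition of $\xi$.

Now let $e = g$, and let $\alpha: \cC \to J^g_{k,m} \times \pp^1$ be the degree $k$ cover, so that $\E = \alpha_*\cL$. By adjunction, $c_1(\omega_f)$ is a multiple of $z$. Grothendieck--Riemann--Roch therefore gives
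\[\ch(\E) = \alpha_*\big(\ch(\cL)(1 - cz)\big)\]
for a constant $c$. In particular, $k\epsilon = f_*(c_1(\cL)z)$, so $\xi = c_1(\cL) - \epsilon$. Comparing with \eqref{bp}, we obtain $b_j = f_*(\xi^jz)$ and $p_j = f_*(\xi^{j+1})/(j+1) - cb_j$.
\end{proof}

\subsection{A space of singular points}
For $P \in T$, write $\cc_P$ for the skyscraper sheaf. We define two closed subschemes of the products of $T$ with relative Quot schemes over $M$:
\begin{align*}
G &= \{(P,\ F \supset F_1) : F/F_1 \cong \cc_P\}, \\
\Sigma &= \{(P,\ F \supset F_1 \supset F_2) : F/F_1 \cong \cc_P,\ F_1/F_2 \cong \cc_P^{\oplus 2}\}.
\end{align*}
In families, we require the ideal of $P$ to annihilate each of the two quotients. Both schemes are proper over $M$, since $P$ lies on the spectral curve. As before, the quotients form bundles $\Q_1$ and $\Q_2$.

\begin{lem} \label{onto}
The image of $\Sigma \to M$ is $M \smallsetminus J^g_{k,m}$.
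\end{lem}
\begin{proof}
We work over the local ring $(\cO, \fm)$ of $T$ at $P$. A pure one-dimensional module has a minimal presentation by a square matrix with entries in $\fm$, whose determinant defines its Fitting support. The sheaves $F$ and $F_1$ have the same Fitting support $C$. Thus, if $F_1$ needs two generators, then $C$ is singular at $P$.

Conversely, suppose $C$ is singular at $P$. We must find $F_1 \subset F$ of colength $1$ that needs at least two generators. Let $A$ be a minimal presentation matrix of $F$. If $A$ has size $1$, then $F \cong \cO_C$, and we take $F_1 = \fm F$. If $A$ has size at least $3$, any $F_1$ works. Suppose $A$ has size $2$. For a row vector $\lambda \in \cc^2$, the entries of $\lambda A$ give two elements of $\fm/\fm^2$. Their determinant is a quadratic form in $\lambda$, so it vanishes for some $\lambda \neq 0$. Changing basis, we may assume $\lambda = (1,0)$. Take $F_1 = (\fm \oplus \cO)/\operatorname{im} A$. Then $F_1/\fm F_1$ is the quotient of $\fm/\fm^2 \oplus \cc$ by a subspace of dimension at most $1$, as required.
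\end{proof}

\begin{lem} \label{sigma}
The schemes $G$ and $\Sigma$ are smooth and irreducible, of dimensions $\dim M + 1$ and $\dim M - 1$. As an algebra over $A^*(M)$, the ring $A^*(\Sigma)$ is generated by $z$ and the Chern classes of $\Q_1$ and $\Q_2$.
\end{lem}
\begin{proof}
The fibers $G_o$ and $\Sigma_o$ over $o \in T$ are spaces $N_\tau$ of punctual type. For $G_o$, we take $s = r_1 = 1$ and $\mu = \nu \equiv 1$, so its dimension is $\dim M - 1$. For $\Sigma_o$, we take $(r_1,r_2) = (1,2)$ and $\mu(i) = \nu(i) = \min(i+1,2)$. Here $h_\mu = h_\nu = 2$ and $h_{\mathrm{id}} = 7$, so its dimension is $\dim M - 3$.

Translations of the chart at infinity extend to automorphisms of $S$, and there is an automorphism of $S$ exchanging the two charts. These act on $M$, preserving the universal sheaf up to a line bundle from $M$. Hence, over each chart, $G$ and $\Sigma$ are isomorphic to $G_o \times \Aff^2$ and $\Sigma_o \times \Aff^2$. They are non-empty by Lemma \ref{onto}, so the first claim follows from Lemma \ref{smooth} and Proposition \ref{gen}.

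For the second claim, $\Sigma$ is the union of an open set $\Sigma_o \times \Aff^2$ and a divisor $\Sigma_o \times \Aff^1$ of class $z$. By Proposition \ref{gen}, the stated classes generate the Chow ring of each piece over $A^*(M)$. We conclude by excision and the projection formula.
\end{proof}

\subsection{Pushing forward from $\Sigma$}
We now describe $G$ and $\Sigma$ as zero loci. Let $\pp \to M \times \pp^1$ be the bundle of rank $1$ quotients of $\E$, with tautological sequence
\[0 \to \mathcal{H} \to \E \to \Q_1 \to 0.\]
By \eqref{res}, a point of $G$ is a hyperplane in a fiber of $E$ that is preserved by $\varphi$. The point $P$ records the eigenvalue on the quotient. Thus, $G$ maps bijectively onto the zero locus of the map $\mathcal{H} \to \Q_1(m)$ induced by $\varphi$. By Lemma \ref{sigma}, this locus has the expected codimension $k-1$.

Given a point of $G$, let $E'$ be the kernel of $\gamma^*E \to F/F_1$. Locally at $P$, it is isomorphic to $\fm \oplus \cO^{\oplus k-1}$. The spaces $E'/\fm E'$ form a vector bundle $\W$ of rank $k+1$ on $G$. It is a subquotient of the bundle of first order principal parts of $\gamma^*\E$, and it sits in an exact sequence
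\begin{equation} \label{W}
0 \to \Omega_T \otimes \Q_1 \to \W \to \mathcal{H} \to 0.
\end{equation}
By \eqref{res}, $F_1/\fm F_1$ is the cokernel of the map $\E(-m) \to \W$ induced by $y - \varphi$. Hence, inside the Grassmann bundle of rank $2$ quotients $\W \to \Q_2$, the variety $\Sigma$ maps bijectively onto the zero locus of $\E(-m) \to \Q_2$. This locus has the expected codimension $2k$, again by Lemma \ref{sigma}.

\begin{lem} \label{push}
The image of the pushforward $A^*(\Sigma) \to A^*(M)$ is contained in $\fb$.
\end{lem}
\begin{proof}
By Lemma \ref{sigma} and the projection formula, it suffices to consider the product of a monomial in $z$ and $c_1(\Q_1)$ with a homogeneous symmetric polynomial $h$ in the Chern roots of $\Q_2$.

Let $e_1, \ldots, e_k$ be the Chern roots of $\E(-m)$, and let $w_1, \ldots, w_{k+1}$ be those of $\W$. Up to a positive constant, the pushforward of $h$ to $G$ is
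\[\Phi = \sum_{a < b} h(w_a,w_b)\, \frac{\prod_{l=1}^k (w_a - e_l)(w_b - e_l)}{\prod_{c \neq a,b}(w_a - w_c)(w_b - w_c)}.\]
In the formal variables $e_l$ and $w_a$, this is a homogeneous polynomial of degree $\deg h + 2$. It vanishes when we set $w_l = e_l$ for all $l \leq k$, because every term has $a \leq k$.

Let $\eta_1 = c_1(\Q_1)$, and let $\eta_2, \ldots, \eta_k$ be the Chern roots of $\mathcal{H}$. By \eqref{W}, we must substitute
\[e_l = \eta_l - mz \qquad \text{and} \qquad (w_1, \ldots, w_{k+1}) = (\eta_1 - mz,\ \eta_2, \ldots, \eta_k,\ \eta_1 - 2z).\]
As a polynomial in $z$ and the $\eta_l$, the result vanishes at $z = 0$. Since $z^2 = 0$ in $A^*(G)$, we obtain $\Phi = z\Psi$, where $\Psi$ is a homogeneous polynomial of degree $\deg h + 1$ in the Chern classes of $\Q_1$ and $\mathcal{H}$.

We are reduced to pushing forward classes $z\Psi'$ from $G$, where $\Psi'$ is such a polynomial of positive degree. Multiplying by $z$ restricts to the fiber over $\infty$. Thus, we get a multiple of the pushforward of $\Psi' \cdot c_{k-1}(\mathcal{H}^\vee \otimes \Q_1)$ from the bundle of rank $1$ quotients of $\E_\infty$. This is a homogeneous polynomial of degree $\deg \Psi' > 0$ in the Chern classes of $\E_\infty$, so it lies in $\fb$.
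\end{proof}

\begin{prop} \label{open}
Restriction induces an isomorphism $A^*(M)/\fb \cong A^*(J^g_{k,m})$.
\end{prop}
\begin{proof}
Restriction is surjective, and its kernel contains $\fb$ by Lemma \ref{bvan}. A proper surjection induces a surjection of rational Chow groups. By excision and Lemma \ref{onto}, the kernel is therefore the image of $A^*(\Sigma)$, which lies in $\fb$ by Lemma \ref{push}.
\end{proof}

\section{The compactified Jacobian} \label{cusp}

In this section, we show that $A^*(M)/\fb$ is also the cohomology ring of $\overline{J}_{k,mk-1}$, and we prove Theorem \ref{spectral}. We begin with some standard facts about torus actions.

\begin{lem} \label{bb}
Let $Y$ be a smooth quasi-projective variety with an action of $\Gm$. Suppose $Y$ has a proper equivariant map to a vector space with positive weights, and let $Y_0$ be the fiber over $0$.
\begin{enumerate}
\item As ungraded vector spaces, $A^*(Y) \cong A^*(Y^{\Gm})$ and $H^*(Y) \cong H^*(Y^{\Gm})$.
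\item The restriction $H^*(Y) \to H^*(Y_0)$ is an isomorphism.
\item If $A^*(Y)$ is finite-dimensional, then $A^*(Y) \to H^*(Y)$ is an isomorphism.
\end{enumerate}
\end{lem}
\begin{proof}
The fixed locus is smooth and projective, and every orbit has a limit at $0$. By \cite{BB}, $Y$ is filtered by affine bundles over the fixed components. The claim about Chow groups in (1) is then \cite[Theorem 66.2]{EKM}. For the claims about cohomology in (1) and (2), see \cite[Section 1]{HRV}. For a smooth projective complex variety with finite-dimensional Chow groups, the cycle class map is an isomorphism \cite{Ki}. In (3), this applies to the fixed components. The filtration then shows that the cycle class map of $Y$ is surjective, and (1) shows that its source and target have the same dimension.
\end{proof}

\subsection{Flags at infinity}
Take $s = k$, all $r_i = 1$, and $\nu \equiv k$. Comparing colengths, the condition $vF \subset F_k$ forces $F_k = F(-1)$. A chain is then a complete flag in $E_\infty = F/F(-1)$, on which $u$ acts as $\varphi(\infty)$. Let $\widetilde{M}$ be the space with $\mu = \mathrm{id}$, which parametrizes all $\varphi$-invariant flags. Let $N \subset \widetilde{M}$ be the space with $\mu(i) = \min(i+1,k)$, where $\varphi(\infty)$ is also nilpotent. Both are proper over $M$. By Lemma \ref{smooth}, they are smooth of dimensions $\dim M$ and $\dim M - k$. Put $\ell_i = c_1(\Q_i)$, so that $b_j = \sum_i \ell_i^j$.

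\begin{lem} \label{nil}
The restriction $A^*(\widetilde{M}) \to A^*(N)$ is an isomorphism.
\end{lem}
\begin{proof}
The type of $N$ is punctual. By Proposition \ref{gen}, the restriction is surjective and its target is finite-dimensional. Let $\Gm$ act by scaling the fibers of $T$. This action has positive weights on $B$, so Lemma \ref{bb} applies to both spaces. A fixed point of $\widetilde{M}$ lies over the curve $y^k = 0$, and hence lies in $N$. The two spaces thus have the same fixed locus, and their Chow rings have the same dimension.
\end{proof}

In particular, $\widetilde{M}$ is irreducible, and $A^*(\widetilde{M})$ is generated over $A^*(M)$ by the $\ell_i$.

\begin{lem} \label{quot}
Pullback induces an isomorphism $A^*(M)/\fb \cong A^*(N)/\langle \ell_1, \ldots, \ell_k \rangle$.
\end{lem}
\begin{proof}
By Lemma \ref{nil}, we may replace $N$ with $\widetilde{M}$. The map is well defined and surjective by the remarks above. Let $\rho: \widetilde{M} \to M$ be the projection. Inside the flag bundle of $\E_\infty$, the invariant flags form the zero locus of a section of the relative tangent bundle, and this locus has the expected codimension. Hence, there is a constant $c > 0$ such that
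\[\rho_*h(\ell_1, \ldots, \ell_k) = c \sum_{\sigma \in S_k} h(\ell_{\sigma(1)}, \ldots, \ell_{\sigma(k)})\]
for every polynomial $h$. If $h$ has no constant term, the right side lies in $\fb$. Thus $\rho_*$ sends $\langle \ell_1, \ldots, \ell_k \rangle$ into $\fb$. Since $\rho_*\rho^*$ is multiplication by $c \cdot k!$, the map is injective.
\end{proof}

\subsection{Totally ramified curves}
On $N$, extend the chain by $F_{k+1} = F_1(-1)$. Multiplication by $v$ identifies $\Q_1$ with $\Q_{k+1}$. Multiplication by $u$ gives maps of line bundles
\[s_j: \Q_j \to \Q_{j+1}, \qquad 1 \leq j \leq k.\]
Let $X' \subset N$ be the open set where all of the $s_j$ are non-zero.

\begin{lem} \label{xprime}
We have $A^*(X') = A^*(N)/\langle \ell_1, \ldots, \ell_k \rangle$.
\end{lem}
\begin{proof}
We claim that the zero locus of $s_j$ is the bijective image of a space $D_j$ of punctual type, with $\dim D_j = \dim N - 1$. For $j < k$, we modify the type of $N$ by setting $\mu(j-1) = j+1$. This lowers $h_\mu$ by $1$. For $j = k$, we take $s = k+1$, all $r_i = 1$, and
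\[\mu(i) = \begin{cases} i+1 & \text{if } i \leq k-2 \\ k+1 & \text{if } i \geq k-1, \end{cases} \qquad \nu(i) = \begin{cases} k & \text{if } i = 0 \\ k+1 & \text{if } i \geq 1. \end{cases}\]
This satisfies \eqref{type}. Comparing colengths, the conditions on $v$ say that $F_k = F(-1)$ and $F_{k+1} = F_1(-1)$. The conditions on $u$ then say that the chain lies in $N$ and that $s_k = 0$. Here $h_{\mathrm{id}} - h_\mu = k+2$ and $h_\nu = 1$, so $\dim D_k = \dim M - k - 1$, as claimed.

By Proposition \ref{gen}, $A^*(N) \to A^*(D_j)$ is surjective. Hence, the image of the pushforward from $D_j$ is the ideal generated by its class, which is a positive multiple of $\ell_{j+1} - \ell_j$. Since $\sum_{i=1}^k \ell_i = b_1 = 0$, these differences generate the ideal $\langle \ell_1, \ldots, \ell_k \rangle$.
\end{proof}

The curve $y^k = x^{mk-1}$ is integral, so all rank $1$ torsion-free sheaves on it are stable. The fiber of $M \to B$ over this curve is therefore $\overline{J}_{k,mk-1}$.

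\begin{prop} \label{closed}
The cycle class map and restriction induce an isomorphism
\[A^*(M)/\fb \cong H^*(\overline{J}_{k,mk-1}).\]
This ring has dimension $\frac{1}{mk+k-1}\binom{mk+k-1}{k}$.
\end{prop}
\begin{proof}
Given a point of $N$, choose a frame of $E$ near $\infty$ adapted to the flag. Then $\varphi$ is a matrix of functions of $v$ which is strictly lower triangular at $v = 0$. Its subdiagonal entries at $v = 0$ are $s_1, \ldots, s_{k-1}$, and the derivative of its upper right entry is $s_k$. Therefore,
\[\det \varphi \equiv \pm s_1 \cdots s_k\, v \pmod{v^2}.\]
In the coordinates $(x,y)$, every spectral curve coming from $N$ has $\deg a_i \leq mi - 1$ for all $i$. The congruence shows that $X'$ is the locus where the coefficient of $x^{mk-1}$ in $a_k$ is non-zero. Let $X \subset X'$ be the locus where this coefficient is $-1$. Scaling the coordinate $v$ acts on the coefficient with weight $\pm 1$, so $X' \cong X \times \Gm$. Hence $X$ is smooth, and Lemmas \ref{quot} and \ref{xprime} give
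\[A^*(M)/\fb \cong A^*(X') \cong A^*(X).\]

Let $B_1 \subset B$ be the affine space of equations with $\deg a_i \leq mi-1$ and $a_k = -x^{mk-1} + \cdots$. For a sheaf over $B_1$, the endomorphism $\varphi(\infty)$ is nilpotent, so it has an invariant flag. All $s_j$ are non-zero for this flag, so $\varphi(\infty)$ has a single Jordan block and the flag is unique. Thus, $X$ maps properly and bijectively onto the preimage of $B_1$ in $M$.

Now let $\Gm$ act on $T$ with weight $k$ on $x$ and weight $mk-1$ on $y$. This action preserves $X$. Apart from $y^k$ and $x^{mk-1}$, every monomial that occurs in $B_1$ has weight less than $k(mk-1)$. Taking $y^k = x^{mk-1}$ as the origin, $B_1$ is therefore a vector space with positive weights. The central fiber of $X \to B_1$ is homeomorphic to $\overline{J}_{k,mk-1}$. The fixed points in this fiber are the monomial modules, and there are $\frac{1}{mk+k-1}\binom{mk+k-1}{k}$ of them; see \cite[Section 4]{Be2} or \cite[Section 2.3]{OY}. The proposition now follows from Lemma \ref{bb}.
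\end{proof}

\subsection{Proof of Theorem \ref{spectral}} \label{degree}
By Proposition \ref{gen}, the ring $A^*(M)/\fb$ is generated by the $p_j$. Since $\E$ has rank $k$, its Chern character is determined by the components of degree at most $k$, so $p_1, \ldots, p_{k-1}$ suffice. For $e = g$, the theorem thus follows from Propositions \ref{open} and \ref{closed}.

For general $e$, consider the finite \'etale map of degree $k^{2g}$
\[\beta: J^e_{k,m} \to J^0_{k,m}, \qquad L \mapsto L^{\otimes k}(-e).\]
We claim that $\beta^*$ is an isomorphism of Chow rings. Since $\beta_*\beta^* = k^{2g}$, this is equivalent to the identity $\beta^*\beta_* = k^{2g}$. The identity can be checked after the finite \'etale base change $\beta^{-1}(0) \to B^\circ$, because pullback along it is injective. After this base change, $\beta$ is multiplication by $k$ on an abelian scheme. Its pullback is then diagonalizable with non-zero eigenvalues \cite[Theorem 2.19]{DM}, which proves the claim.

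The pullback of $\xi$ under $\beta$ is $k\xi - ez$. By Lemma \ref{bvan}, we have $\beta^*p_j = k^{j+1}p_j$. Taking $e = g$, we see that the $p_j$ generate $A^*(J^0_{k,m})$, and it follows that they generate for all $e$. The ideal of relations on $J^e_{k,m}$ is obtained from the one on $J^0_{k,m}$ by the substitution $p_j \mapsto k^{j+1}p_j$. This description does not involve $e$, so the proof is complete. \qed

\section{Plane curves and diagonal harmonics} \label{plane}

We now set $k = d \geq 4$, $m = 1$ and $n = d-1$. Then $T$ is the complement of a point $O \in \pp^2$, and $B^\circ \subset U$ is the set of smooth curves that miss $O$. On these curves $c_1(\omega_f) = (d-3)z$, so our two definitions of $\xi$ agree.

\subsection{Reduction to spectral curves}
Let $J_U \to U$ be the relative Picard scheme of degree $e$, so that $J^e_d = [J_U/\PGL_3]$.

\begin{lem} \label{reduce}
The pullback maps $A^*(J^e_d) \to A^*(J_U) \to A^*(J^e_{d,1})$ are isomorphisms.
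\end{lem}
\begin{proof}
Let $H$ and $h$ be the hyperplane classes of $\pp^2 = \pp V$ and $|\cO_{\pp^2}(d)|$. Since $[J_U/\SL_3]$ is a $\mu_3$-gerbe over $J^e_d$, we may work $\SL_3$-equivariantly. The first map is then the quotient by the Chern classes $c_2$ and $c_3$ of $V$ \cite{Vi}. The partial derivatives of the universal equation have no common zero on $U \times \pp^2$. Hence, the top Chern class of $V^\vee \otimes \cO((d-1)H + h)$ vanishes:
\[((d-1)H + h)^3 + c_2((d-1)H + h) - c_3 = 0.\]
We substitute $H^3 = -c_2H - c_3$ and take the coefficients of $H^2$, $H$ and $1$ in turn. This gives
\[3(d-1)^2h = 0, \qquad \big((d-1)^3 - (d-1)\big)c_2 = 0, \qquad \big((d-1)^3 + 1\big)c_3 = 0.\]
Thus $h = c_2 = c_3 = 0$, and the first map is an isomorphism.

Next, let $f: \cC \to J_U$ be the universal curve. Taking $c_2$ in the normal bundle sequence gives $3H^2 = d(3-d)H^2$, so $H^2 = 0$ on $\cC$. The complement $Z = J_U \smallsetminus J^e_{d,1}$ is identified with the fiber of $\cC \to \pp^2$ over $O$. This map is a Zariski locally trivial fibration, because $\SL_3 \to \pp^2$ has local sections. Hence, every class on $Z$ is the restriction of some $w \in A^*(\cC)$. Its pushforward to $J_U$ is $f_*(wH^2) = 0$. By excision, the second map is an isomorphism.
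\end{proof}

\subsection{Sheaves on a curve with an ordinary multiple point}
Let $\Fl_n$ be the variety of complete flags in $\cc^n$. Its cohomology ring is $\qq[x_1, \ldots, x_n]/\langle \sum_i x_i^j : j \geq 1 \rangle$, where the $x_i$ are the Chern classes of the tautological line bundles. Thus, the target of the map in Theorem \ref{main} is $H^*(\Fl_n)[y_1, \ldots, y_n]$. We construct the map by equivariant localization on an affine Springer fiber, as in \cite{GKM2,Kiv}.

\begin{lem} \label{hom}
There is a ring homomorphism $A^*(M)/\fb \to H^*(\Fl_n)[y_1, \ldots, y_n]$ sending $p_j$ to $\sum_i y_ix_i^j$ for all $j \geq 1$.
\end{lem}
\begin{proof}
Let $\Pi$ be a polynomial such that $\Pi(p_1, p_2, \ldots) \in \fb$. Since $\zz^n$ is Zariski dense, it suffices to show for each $\lambda \in \zz^n$ that
\begin{equation} \label{goal}
\Pi\Big(\sum_i \lambda_ix_i,\ \sum_i \lambda_ix_i^2,\ \ldots\Big) = 0 \in H^*(\Fl_n).
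\end{equation}

Let $C$ be the spectral curve $y^{n+1} + \prod_{i=1}^n (y - ix) = 0$. It is integral, because its equation is a sum of coprime forms of consecutive degrees. At the origin, it has $n$ branches $y = \phi_i(x) = ix + \cdots$. Write $R = \cc[[x]]$ and $\phi = \operatorname{diag}(\phi_1, \ldots, \phi_n)$. The completed local ring of $C$ is $R[\phi] \subset R^n$.

Choose $r \geq \max_i |\lambda_i|$. Let $Y$ be the reduced projective scheme of $R$-lattices $\Lambda$ such that
\[x^rR^n \subset \Lambda \subset x^{-r}R^n, \qquad \phi\Lambda \subset \Lambda, \qquad \dim \Lambda/x^rR^n = \sum_i (\lambda_i + r).\]
This is the intersection of the affine Springer fiber of $\phi$ with a closed union of Iwahori orbits. All $\phi_i$, and all $\phi_a - \phi_b$ with $a \neq b$, have valuation $1$. For such $\phi$, the non-empty intersections with Iwahori orbits are affine spaces \cite[Theorem 0.2 and Section 3]{GKM3}. Hence, $Y$ has no odd cohomology.

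Fix a line bundle $L$ on $C$, trivialized near the origin. Let $F_\Lambda$ be the torsion-free sheaf that agrees with $L$ away from the origin and has completed stalk $\Lambda$. We choose the degree of $L$ so that $\chi(F_\Lambda) = 1$. These sheaves form a flat family: it is an extension of the vector bundle $\V$ on $Y$ with fibers $\Lambda/x^rR^n$ by a constant family. We obtain a morphism $Y \to M$. Since $\V$ is supported over $x = 0$, the pushforward of the family to $Y \times \pp^1$ has Chern character $k + z(\mathrm{const} + \ch \V)$. The left side of \eqref{bp} is unchanged by twisting with a line bundle from the base. Therefore, for $j \geq 1$, the class $b_j$ pulls back to $0$ and $p_j$ pulls back to $j! \ch_j(\V)$.

The diagonal torus $\TT = \Gm^n$ commutes with $\phi$, so it acts on $Y$ and on $\V$. Write $H^*_\TT(\mathrm{pt}) = \qq[t_1, \ldots, t_n]$. The fixed points are the lattices $\Lambda_\omega = \bigoplus_i x^{-\omega_i}R$ with $|\omega_i| \leq r$ and $\sum \omega_i = \sum \lambda_i$. We write $w(\omega)$ for the restriction of $w \in H^*_\TT(Y)$ to $\Lambda_\omega$. The class
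\[\tilde{p}_j = j! \ch_j^\TT(\V) - r\sum_i t_i^j\]
lifts $p_j$ and satisfies $\tilde{p}_j(\omega) = \sum_i \omega_it_i^j$. As $Y$ has no odd cohomology, we have $H^*(Y) = H^*_\TT(Y)/\langle t_1, \ldots, t_n \rangle$. Thus,
\begin{equation} \label{inideal}
\Pi(\tilde{p}_1, \tilde{p}_2, \ldots) \in \langle t_1, \ldots, t_n \rangle \subset H^*_\TT(Y).
\end{equation}

Suppose $\omega$ and $\omega'$ index fixed points, and that $\omega'$ is obtained from $\omega$ by adding $1$ to the $a$th entry and subtracting $1$ from the $b$th. The two-dimensional space $(\Lambda_\omega + \Lambda_{\omega'})/(\Lambda_\omega \cap \Lambda_{\omega'})$ is annihilated by $x$ and $\phi$. Its lines form a $\pp^1$ in $Y$ joining the two fixed points, on which $\TT$ acts with weight $\pm(t_a - t_b)$. Hence, $w(\omega) \equiv w(\omega')$ modulo $t_a - t_b$. Repeating this step, we find that the same congruence holds when $\omega'$ is obtained from $\omega$ by exchanging the $a$th and $b$th entries.

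On the other hand, by \cite[Theorem 1.2.2]{GKM1}, restriction to the fixed points identifies $H^*_\TT(\Fl_n)$ with the ring of tuples of polynomials $(w_\sigma)_{\sigma \in S_n}$ such that $w_\sigma \equiv w_{(a\,b)\sigma}$ modulo $t_a - t_b$. The equivariant class $x_i$ corresponds to $(t_{\sigma(i)})_\sigma$. Define $\sigma\lambda$ by $(\sigma\lambda)_{\sigma(i)} = \lambda_i$. We have shown that
\[H^*_\TT(Y) \to H^*_\TT(\Fl_n), \qquad w \mapsto (w(\sigma\lambda))_\sigma\]
is a well defined homomorphism of $\qq[t_1, \ldots, t_n]$-algebras. It sends $\tilde{p}_j$ to $\sum_i \lambda_ix_i^j$. Applying it to \eqref{inideal} and setting all $t_i = 0$ gives \eqref{goal}.
\end{proof}

\subsection{Proofs of Theorem \ref{main} and Corollary \ref{qt}}
The space of \emph{diagonal harmonics} $DH_n$ consists of the polynomials in $x_1, \ldots, x_n, y_1, \ldots, y_n$ annihilated by $\sum_i \partial_{x_i}^a\partial_{y_i}^b$ whenever $a + b > 0$. Put $\Delta_n = \prod_{a<b}(x_a - x_b)$ and $E_j = \sum_i y_i\partial_{x_i}^j$ for $j \geq 1$. We need the following results, from \cite[Theorems 3.10 and 4.2]{Ha} and \cite{GH}.

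\begin{thm}[Haiman; Garsia--Haiman] \label{haiman}
The space $DH_n$ is generated from $\Delta_n$ by the operators $\partial_{x_i}$ and $E_j$. Its subspace of alternating polynomials has bigraded Hilbert series $C_n(q,t)$. Moreover, $C_n(q,1) = \sum_\lambda q^{\binom{n}{2} - |\lambda|}$, where $\lambda$ runs over the $\frac{1}{n+1}\binom{2n}{n}$ partitions contained in $(n-1, \ldots, 1)$.
\end{thm}

The operators $\partial_{x_i}$ and $E_j$ commute with each other, and the $E_j$ commute with $S_n$. The only alternating elements of $\qq[\partial_{x}]\Delta_n$ are the multiples of $\Delta_n$. Hence, the alternating part of $DH_n$ is $\qq[E_1, E_2, \ldots]\Delta_n$.

The annihilator of $\Delta_n$ in $\qq[\partial_x]$ is generated by the power sums. Thus, $h(x,y) \mapsto h(\partial_x,y)\Delta_n$ is injective on $H^*(\Fl_n)[y_1, \ldots, y_n]$. It identifies the image of the homomorphism of Lemma \ref{hom} with the alternating part of $DH_n$. This image therefore has dimension
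\[\frac{1}{n+1}\binom{2n}{n} = \frac{1}{2d-1}\binom{2d-1}{d}.\]
By Proposition \ref{closed}, this is also the dimension of $A^*(M)/\fb$, so the homomorphism is injective. Proposition \ref{open}, Theorem \ref{spectral} and Lemma \ref{reduce} identify $A^*(M)/\fb$ with $A^*(J^e_d)$, matching the classes $p_j$. Since $x_i^n = 0$ in $H^*(\Fl_n)$, we have $p_j = 0$ for $j \geq d-1$.

To pass to $\sJ^e_d$, we use the argument for $\Gm$-gerbes in \cite[Section 6.4]{La}. The line bundle $\langle \cL, \omega_f \rangle$ has first Chern class $\kappa_{0,1}$, and scalars act on it with weight $2g-2$. It defines a $\mu_{2g-2}$-gerbe $\sJ^e_d \to J^e_d \times \mathrm{B}\Gm$. Hence $A^*(\sJ^e_d) = A^*(J^e_d)[\kappa_{0,1}]$, and Theorem \ref{main} is proved.

We turn to Corollary \ref{qt}. On $J^0_d$, multiplication by $N$ pulls $p_j$ back to $N^{j+1}p_j$. A monomial of codimension $i$ with $r$ factors therefore lies in $A^i_{(i-r)}$. The corresponding harmonic has degree $g-i$ in $x$ and degree $r$ in $y$. The first two claims now follow from Theorem \ref{haiman}.

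Every partition of $i \leq n-1$ is contained in $(n-1, \ldots, 1)$, and so is every partition of $n$ other than $(n)$ and $(1^n)$. Comparing with the number of monomials in $p_1, \ldots, p_{n-1}$, we find no relations in codimension less than $n$, and one in codimension $n$. In $H^*(\Fl_n)$ we have $x_a^n = 0$ and $\sum_{j=0}^n x_a^jx_b^{n-j} = 0$ for all $a$ and $b$. Hence,
\[\sum_{j=1}^{n-1} p_jp_{n-j} \mapsto \sum_{a,b} y_ay_b \sum_{j=1}^{n-1} x_a^jx_b^{n-j} = 0,\]
which identifies this relation. \qed

\begin{rem}
The presentations in the introduction can be read off from
\begin{align*}
C_3(q,t) &= (q^3 + q^2t + qt^2 + t^3) + qt, \\
C_4(q,t) &= (q^6 + q^5t + \cdots + t^6) + (q^4t + q^3t^2 + q^2t^3 + qt^4) + (q^3t + q^2t^2 + qt^3).
\end{align*}
Indeed, $p_2^2 + 2p_1p_3$ is the relation just found, and each monomial relation lies in a bidegree that does not occur. The listed relations leave at most $5$ and $14$ independent monomials respectively, so there are no others.
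\end{rem}

\subsection{Proof of Corollary \ref{coh}}
We first treat $J = J^g_{d,1}$. By Proposition \ref{gen} and Lemma \ref{bb}(3), the cycle class maps of $M$ and $\Sigma_o$ are isomorphisms. In particular, $H^*(M)$ is pure. The stratification in the proof of Lemma \ref{sigma} shows that the Borel--Moore homology of $\Sigma$ is spanned by algebraic cycles.

We use two standard properties of weights \cite[Section 8.2]{De}. Restriction from a smooth variety to an open subset is surjective on lowest weight cohomology, and a proper surjection is surjective on lowest weight Borel--Moore homology. By the first, the image of $H^*(M) \to H^*(J)$ is the lowest weight part. By the second, together with purity and Lemma \ref{onto}, the kernel is the image of the Borel--Moore homology of $\Sigma$. This is the image of $A^*(\Sigma)$. Hence, $A^*(J)$ maps isomorphically onto the lowest weight part of $H^*(J)$. The maps $\beta$ of Section \ref{degree} induce isomorphisms on the cohomology of fibers, and so on the cohomology of total spaces. The same conclusion therefore holds for every $J^e_{d,1}$.

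By Lemma \ref{reduce}, it remains to show that $H^*(J^e_d) \to H^*(J_U) \to H^*(J^e_{d,1})$ is injective in lowest weight. The first map is injective by the Leray--Hirsch theorem, since $c_2 = c_3 = 0$. In lowest weight, the kernel of the second map is the Gysin image of the lowest weight cohomology of the divisor $Z$ from the proof of Lemma \ref{reduce}. Since $Z \times \Aff^2$ is open in $\cC$, these classes are restricted from $\cC$. Their Gysin images vanish because $H^2 = 0$ on $\cC$. \qed

\end{document}
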